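\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint,enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,width=160mm,top=30mm,bottom=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1: #2}\par}
\newcommand{\R}{\mathbb R}
\newcommand{\Zs}{\mathbb Z^2_*}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\e}{\mathbf e}
\newcommand{\vare}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diver}{\operatorname{div}}
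\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\Qp}{Q^{\mathrm{pl}}}
\newcommand{\Sym}{\R^{2\times2}_{\mathrm{sym}}}

\title{Mechanical properties of randomly perturbed elastic plates:\\ logarithmic softening and the Poisson ratio $-1/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how random transverse shifts change the stiffness of a thin, three-dimensional, linearly elastic plate. In units of the thickness, the shift is a Gaussian free field cut off at a length $\vare$. This is a two-dimensional counterpart of the randomly shifted rods of Dondl, Luo, Neukamm and Wolff-Vorbeck, and it is the critical case of the warped membranes of Ko\v smrlj and Nelson. For every homogeneous material, isotropic or not, and every fixed amplitude, we prove that the effective Young's modulus vanishes like $|\log\vare|^{-1/2+o(1)}$, that the in-plane response becomes isotropic, and that the Poisson ratio converges in probability to $-1/3$. For isotropic materials we obtain closed formulas for the Young's modulus, the Poisson ratio and the bending rigidity of the shallow shell surrogate, with error $|\log\vare|^{-1/4+o(1)}$. In particular, the self-consistent screening approximation is asymptotically exact for this model.

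\medskip
\textbf{Keywords:} Stochastic homogenization, elastic plates, anomalous elasticity.

\textbf{MSC2020:} 74Q15, 74K25, 35B27, 60H25
\end{abstract}

\tableofcontents

\section{Introduction}
Thin parts produced by additive manufacturing deviate from their design, and one would like to know how such errors in the geometry propagate to the effective moduli. Dondl, Luo, Neukamm and Wolff-Vorbeck \cite{DLNW} studied this question for a rod of thickness $h$ whose cross-sections are shifted by $h$ times a process with stationary increments. They derived a one-dimensional surrogate model and quantified its homogenization, with the aim of bounding the probability that the Young's modulus misses a reference value by more than a given threshold. For a homogeneous material, and in their scaling, the shifts leave no trace in the limit. Their rates rest on explicit one-dimensional correctors.

We address the same question for plates, where correctors are not explicit and the answer is of a different kind. We consider the body
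\begin{equation}\label{eq:body}
O^{\vare,h}=\{(x,x_3)\in\T\times\R:\ |x_3-h\theta(x)|<h/2\},\qquad \T=(\R/2\pi\mathbb Z)^2 .
\end{equation}
On a line, a shift with stationary, rapidly decorrelating increments typically has the power spectrum $|q|^{-2}$ at long wavelengths. We keep this spectrum and take for $\theta$ a Gaussian free field of amplitude $\sigma$ with shortest wavelength of order $\vare$. All scales between $\vare$ and $1$ then contribute equally to its variance $\sigma^2|\log\vare|+O(1)$.

Let the material be isotropic, with Young's modulus $Y$, Poisson ratio $\nu$ and scaled bending rigidity $\kappa=Y/(12(1-\nu^2))$. We prove that the effective moduli are asymptotically
\begin{equation}\label{eq:eff}
Y^\eff=\frac{Y}{\lambda_\vare},\quad
\nu^\eff=-\frac13+\frac{\nu+\frac13}{\lambda_\vare},\quad
\kappa^\eff=\kappa\lambda_\vare,\qquad
\lambda_\vare:=\sqrt{1+9(1-\nu^2)\sigma^2|\log\vare|}.
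\end{equation}
The first two formulas hold, with bounds on threshold probabilities, for the three-dimensional body whenever $h\le\vare|\log\vare|^{-7}$. The third is proved for the two-dimensional surrogate. The amplitude $\sigma$ need not be small. We also prove that the limit $-1/3$ is universal: it is attained for every anisotropic material. Thus a plate whose slope tends to zero uniformly loses its tensile stiffness, and it widens when it is stretched.

This behavior was predicted by Ko\v smrlj and Nelson \cite{KN}, who considered shallow shells with a Gaussian height profile of spectrum $|q|^{-d_h}$. Using numerics and the self-consistent screening approximation, which discards all crossing diagrams from a divergent series, they found size-dependent moduli for $d_h\ge2$, logarithmic dependence at $d_h=2$, and a universal Poisson ratio. The value $-1/3$ goes back to Le Doussal and Radzihovsky \cite{LR}, who applied that approximation to thermally fluctuating membranes. For those membranes, expansions in the codimension indicate that it is not exact \cite{BKGM}. We know of no earlier proof of the predictions of \cite{KN} for any $d_h\ge2$. Stochastic homogenization of plates with stationary, uniformly elliptic coefficients, as in \cite{HPV}, leads to finite nonzero moduli and does not cover this situation.

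The closest rigorous results concern diffusion in the curl of the Gaussian free field. There the diffusivity grows like the square root of a logarithm. This was shown up to double logarithms in \cite{CHT}, up to constants in \cite{CMOW}, and with the sharp constant in \cite{ABK}; see \cite{ABK2} for slightly supercritical fields. Sharp asymptotics for the critical stochastic Burgers equation were obtained in \cite{CMT}. Our problem is a fourth-order system in which two elasticity tensors are renormalized jointly, and their limiting shape is not fixed by symmetry.

The proof has three parts. First, a weighted inequality in Wiener chaos bounds the resolvent at its correct order, up to double logarithms. The splitting into diagonal and exchange terms follows \cite{LQSY,CHT}, and the use of unequal weights to separate creation from annihilation is in the spirit of \cite{CMT}. Second, we show that the long-wave part of the response to a plane wave is nearly deterministic. For this we construct a set of chaos configurations that is closed under annihilation and that creation rarely leaves. Third, Gaussian integration by parts, used as in random matrix theory \cite{KKP}, gives the self-consistent equations of \cite{KN} with a controlled error, and we determine the asymptotics of their solutions.

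\subsubsection*{Outline of the paper}
Section~\ref{s:model} describes the model and its surrogate. Section~\ref{s:results} states the two theorems and deduces them from four propositions on the resolvent. These are proved in Section~\ref{s:proofs}. Appendix~\ref{s:chaos} collects the facts on Wiener chaos that we use.

\section{Uncertainty modelling for plates}\label{s:model}
\subsection{The three-dimensional model}
Throughout, $\vare$ is small, and
\[
t:=|\log\vare|,\qquad \ell:=\log t,\qquad \Zs:=\mathbb Z^2\setminus\{0\},\qquad \mathcal Z:=\{q\in\Zs:|q|\le1/\vare\}.
\]
We extend $2\times2$ matrices by zero to $3\times3$ matrices. The dual of a positive definite quadratic form $Q$ on symmetric matrices is $Q^*(\Sigma):=\sup_F(2\Sigma:F-Q(F))$.

\begin{assumption}[Material and perturbation]\label{ass}\mbox{}
\begin{itemize}
\item[(A1)] $Q$ is a quadratic form on $\R^{3\times3}$ with $\alpha_1|\sym F|^2\le Q(F)\le\alpha_2|\sym F|^2$, where $\alpha_1>0$.
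\item[(A2)] For some $0<\sigma\le\sigma_0$ and a Lipschitz function $\chi:[0,1]\to[0,\infty)$ with $\chi(0)=1$,
\[
\theta(x)=\sum_{q\in\mathcal Z}\sqrt{S_q}\,g_qe^{iq\cdot x},\qquad S_q:=\frac{\sigma^2\chi(\vare|q|)}{2\pi|q|^2}.
\]
The $g_q$ are standard complex Gaussians, independent except that $g_{-q}=\overline{g_q}$.
\end{itemize}
\end{assumption}
The number $\sigma_0$ is arbitrary, and we set $S_q=0$ for $q\notin\mathcal Z$. The material is \emph{isotropic} if $Q^*(\Sigma)=Y^{-1}((1+\nu)|\Sigma|^2-\nu(\tr\Sigma)^2)$.

\begin{definition}[Effective moduli]
The effective energy of the body \eqref{eq:body} under a macroscopic strain $F\in\Sym$ is
\[
E^{\vare,h}(F):=\inf\Big\{\fint_{O^{\vare,h}}Q(F+\nabla v):\ v\in H^1(O^{\vare,h};\R^3)\Big\}.
\]
Its compliance is $J^{\vare,h}:=(E^{\vare,h})^*$. Writing $J^{\vare,h}(\cdot,\cdot)$ for the associated bilinear form, we set
\[
Y^{\vare,h}:=\frac1{J^{\vare,h}(\e_1\otimes\e_1)},\qquad
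\nu^{\vare,h}:=-Y^{\vare,h}J^{\vare,h}(\e_1\otimes\e_1,\e_2\otimes\e_2).
\]
\end{definition}
The displacements $v$ are periodic in $x$, and the faces of the plate are traction free. The random variables $Y^{\vare,h}$ and $\nu^{\vare,h}$ are the outcome of a tensile test in direction $\e_1$.

\subsection{The two-dimensional surrogate model}
Let $\Qp(F):=\min_{a\in\R^3}Q(F+a\otimes\e_3)$ for $F\in\Sym$. Its dual is the restriction of $Q^*$ to $\Sym$. For $u\in H^1(\T;\R^2)$ and $w\in H^2(\T)$ define
\[
\mathcal E^\vare(F,u,w):=\fint_\T\Qp(F+\sym\nabla u-\theta\nabla^2w)+\tfrac1{12}\Qp(\nabla^2w)\,dx,
\]
and set $E^\vare(F):=\min_{u,w}\mathcal E^\vare(F,u,w)$ and $J^\vare:=(E^\vare)^*$. With $u=\bar u+\theta\nabla w$, the first strain becomes $F+\sym(\nabla\bar u+\nabla\theta\otimes\nabla w)$. This is the linear shallow shell model \cite{CM} used in \cite{KN}, and the analogue of the rod surrogate in \cite{DLNW}. Since $E^\vare$ will tend to zero, we need a bound on its \emph{relative} error.

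\begin{proposition}[Dimension reduction]\label{p:dim}
Let $\Theta:=1+\|\theta\|_{L^\infty}$ and suppose that $\rho:=\Theta^6h/\vare\le1$. Then, with $C=C(\alpha_1,\alpha_2)$,
\[
(1+C\rho)^{-1}E^\vare\le E^{\vare,h}\le(1+C\rho)E^\vare .
\]
Consequently, if $h\le\vare t^{-7}$ and $\vare$ is small, then $|J^{\vare,h}-J^\vare|\le Ct^{-1}J^\vare$ with probability at least $1-\vare$, where $C$ now also depends on $\sigma_0$ and $\chi$.
\end{proposition}
The proof is in Section~\ref{s:dim}. To test the bending stiffness, we apply a transverse load $P\in L^2(\T)$ of mean zero. We denote by $w^\vare$ the mean-zero deflection obtained by minimizing $\mathcal E^\vare(F,u,w)-2\fint Pw$ over $(F,u,w)$. For a flat isotropic plate it solves $\kappa\Delta^2w=P$.

\section{Analytical results}\label{s:results}
Assumption~\ref{ass} is in force from now on.

\subsection{Qualitative convergence for general materials}
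\begin{theorem}[Universal Poisson ratio]\label{t:univ}
Fix $Q$, $\chi$ and $\sigma>0$, and let $0<h=h(\vare)\le\vare t^{-7}$. There are a constant $C$ and deterministic numbers $Y_\vare$, with $\ell^{-C}\le Y_\vare\sqrt t\le\ell^C$ for small $\vare$, such that for every $\Sigma\in\Sym$,
\[
Y_\vare J^{\vare,h}(\Sigma)\to\tfrac13\big(2|\Sigma|^2+(\tr\Sigma)^2\big)\qquad\text{in probability as }\vare\to0.
\]
In particular, $Y^{\vare,h}/Y_\vare\to1$ and $\nu^{\vare,h}\to-\frac13$ in probability.
\end{theorem}

\subsection{Quantitative convergence for isotropic materials}
The isotropic compliance with the moduli $Y^\eff,\nu^\eff$ of \eqref{eq:eff} is
\[
J^\eff(\Sigma)=Q^*(\Sigma)+\frac{\lambda_\vare-1}{3Y}\big(2|\Sigma|^2+(\tr\Sigma)^2\big).
\]
\begin{theorem}[Sharp asymptotics]\label{t:iso}
Let the material be isotropic and let $\eta>0$. There is $\vare_0=\vare_0(\eta,Y,\nu,\sigma_0,\chi)>0$ such that the following holds for all $\vare\le\vare_0$ and $0<\sigma\le\sigma_0$.
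\begin{enumerate}[label=(\alph*)]
\item (Compliance). For all $\Sigma\in\Sym$ we have $\E|J^\vare(\Sigma)-J^\eff(\Sigma)|\le t^{-\frac14+\eta}J^\eff(\Sigma)$.
\item (Threshold probabilities). For all $0<h\le\vare t^{-7}$ and $0<a\le1$,
\[
\mathbb P\Big(\Big|\frac{Y^{\vare,h}}{Y^\eff}-1\Big|+|\nu^{\vare,h}-\nu^\eff|\ge a\Big)\le a^{-1}t^{-\frac14+\eta}.
\]
\item (Bending). For all $P\in L^2(\T)$ of mean zero,
\[
\E\big[\|\kappa^\eff w^\vare-\Delta^{-2}P\|_{H^1(\T)}^2\big]^{1/2}\le t^{-\frac14+\eta}\|P\|_{L^2(\T)}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Since the estimates are uniform in $\sigma$, they describe the whole crossover. If $\sigma^2t\to0$, the perturbation is invisible in the limit. This includes $\sigma\sim\vare$, which corresponds to the scaling of \cite{DLNW}. If $\sigma^2t\to\infty$, the compliance grows like the square root of the variance of $\theta$, whereas lowest-order perturbation theory gives linear growth. In all cases the response is self-averaging, which \cite{KN} did not expect of warped membranes in general.
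\end{remark}

\begin{remark}
We do not claim that the exponents $\frac14$ and $7$ are optimal. The proofs use Gaussianity and periodicity, and they do not cover the spectra $|q|^{-d_h}$ with $d_h>2$.
\end{remark}

\subsection{Resolvent estimates and Proofs of Theorems~\ref{t:univ} and \ref{t:iso}}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ with $C=C(\alpha_1,\alpha_2,\sigma_0,\chi)$. We write $A\prec B$ if, for every $\eta>0$, we have $A\le t^\eta B$ for all sufficiently small $\vare$, uniformly in $\sigma\le\sigma_0$ and in all wave vectors involved.

For $p,r\in\Zs$ and a unit vector $n$ set
\[
n_p:=\frac p{|p|},\quad m(p,r):=(n_p\cdot n_r^\perp)^2,\quad d^+(n):=\tfrac1{12}\Qp(n\otimes n),\quad d^-(n):=Q^*(n^\perp\otimes n^\perp),
\]
and let $m(p,r):=0$ if $p=0$ or $r=0$. Let $\mathsf H$ be the complex Hilbert space with orthonormal basis $\{e_p^+,e_p^-:p\in\Zs\}$. Its inner product $\la\cdot,\cdot\ra$ is antilinear in the first argument. Functions of $p$ act on $\mathsf H$ by multiplication. Define
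\[
De_p^\pm:=d^\pm(n_p)e_p^\pm,\quad A_qe_p^\pm:=m(p,p+q)e_{p+q}^\mp,\quad T:=\sum_q\sqrt{S_q}\,g_qA_q,\quad G:=(D+iT)^{-1}.
\]
Since $A_q^*=A_{-q}$, the operator $T$ is self-adjoint. Hence $G$ has norm $\lesssim1$ for every sample.

\begin{lemma}[Resolvent representation]\label{l:rep}
Let $c_q:=n_q\cdot\Sigma n_q$, $f_\Sigma:=\sum_q\sqrt{S_q}\,c_qg_qe_q^+$ and $f_P:=\sum_k|k|^{-2}\widehat P(k)e_k^+$. Then
\[
J^\vare(\Sigma)=Q^*(\Sigma)+\la f_\Sigma,Gf_\Sigma\ra,\qquad |r|^2\widehat{w^\vare}(r)=\la e_r^+,Gf_P\ra .
\]
The $++$ and $--$ blocks of $G$ are those of the positive operator $(D+TD^{-1}T)^{-1}$.
\end{lemma}

Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the inner product and norm of $L^2(\Omega;\mathsf H)$. The number operator $\N$ and the space $\mathcal D$ of smooth vectors are defined in Appendix~\ref{s:chaos}. We use the weights
\[
s(p):=\log_+\frac1{\vare|p|},\qquad \lambda(p):=\sqrt{1+\tfrac34\sigma^2s(p)},\qquad W_k(p):=\min\Big\{1,\frac{|k|}{|p|}\Big\}.
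\]
Set $\lambda_*:=\max\lambda=(1+\frac34\sigma^2t)^{1/2}$. For integers $0\le j\le t$ let $\mathcal A_j:=\{q\in\mathcal Z:j\le s(q)<j+1\}$. Finally, put
\[
\bar G_k^\pm:=\E\la e_k^\pm,Ge_k^\pm\ra>0,\qquad R_k^\pm:=(G-\bar G_k^\pm)e_k^\pm,\qquad \widetilde R_k^\pm:=(G^*-\bar G_k^\pm)e_k^\pm .
\]
The next four propositions use only that $d^\pm$ are positive trigonometric polynomials of degree at most four. They therefore also apply to $D=\mathrm{Id}$.

\begin{proposition}[A priori estimate]\label{p:apriori}
For every $j\ge0$ there is $C_j$ such that, for small $\vare$ and all $u\in\mathcal D$,
\[
\|(\N+1)^j\lambda^{1/2}u\|\le\ell^{C_j}\|(\N+1)^{j+1}\lambda^{-1/2}(D+iT)u\|.
\]
In particular,
\begin{equation}\label{eq:Gk}
\|(\N+1)^j\lambda^{1/2}Ge_k^\pm\|\le\ell^{C_j}\lambda(k)^{-1/2},\qquad \bar G_k^\pm\le\ell^{C_0}\lambda(k)^{-1}.
\end{equation}
\end{proposition}

\begin{proposition}[Long-wave fluctuations]\label{p:fluct}
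For all $k\in\Zs$ we have $\E R_k^\pm=0$ and
\[
\|W_k\lambda^{1/2}R_k^\pm\|\prec\sigma\lambda(k)^{-3/2}.
\]
The same holds for $\widetilde R_k^\pm$.
\end{proposition}
This gains a factor $\sigma/\lambda(k)$ over \eqref{eq:Gk}, which allows us to close the equations for $\bar G^\pm$.

\begin{proposition}[Self-consistent equations]\label{p:sc}
Let $B_j^\pm(n):=d^\pm(n)+\sum_{s(r)<j}S_r(n\cdot n_r^\perp)^4\bar G_r^\mp$.
\begin{enumerate}[label=(\alph*)]
\item For $k\in\Zs$ and $j=\lfloor s(k)\rfloor$ we have $|\bar G_k^\pm B_j^\pm(n_k)-1|\prec\sigma\lambda(k)^{-1/2}$.
\item For $|\Sigma|\le1$ we have $\E\big|\la f_\Sigma,Gf_\Sigma\ra-\sum_qS_qc_q^2\bar G_q^+\big|\prec\sigma\lambda_*^{1/2}$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Asymptotics of the averaged resolvent]\label{p:flow}\mbox{}
\begin{enumerate}[label=(\alph*)]
\item If $D=\mathrm{Id}$, then $|\bar G_k^\pm-\lambda(k)^{-1}|\prec\sigma\lambda(k)^{-3/2}$ for all $k\in\Zs$.
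\item For general $D$ and fixed $\sigma$ there are numbers $b_j$ with $\ell^{-C}\le b_j\sqrt j\le\ell^C$ such that $\bar G_k^+=(1+o(1))b_j$ as $\vare\to0$, uniformly for $t^{3/4}\le j\le t-\sqrt t$ and $k\in\mathcal A_j$.
\end{enumerate}
\end{proposition}

In the next two proofs we evaluate lattice sums by Lemma~\ref{l:sums} below, and we use the circle average
\begin{equation}\label{eq:avg}
\fint(n\cdot\Sigma n)^2\,dn=\tfrac18\big(2|\Sigma|^2+(\tr\Sigma)^2\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:univ}]
Set $1/Y_\vare:=\frac38\sigma^2\sum_jb_j$, with the sum over $t^{3/4}\le j\le t-\sqrt t$. This number satisfies the stated bounds. Let $|\Sigma|=1$. By \eqref{eq:Gk}, the shells outside this range contribute at most $\ell^Ct^{3/8}$ to $\sum_qS_qc_q^2\bar G_q^+$. Proposition~\ref{p:flow}(b) and \eqref{eq:avg} thus give
\[
Y_\vare\sum_qS_qc_q^2\bar G_q^+\to\tfrac13\big(2|\Sigma|^2+(\tr\Sigma)^2\big).
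\]
By Lemma~\ref{l:rep} and Proposition~\ref{p:sc}(b), the $L^1(\Omega)$-distance between $J^\vare(\Sigma)$ and $\sum_qS_qc_q^2\bar G_q^+$ is $\prec t^{1/4}$, hence $o(1/Y_\vare)$. Proposition~\ref{p:dim} transfers the limit to $J^{\vare,h}$. The claim on $\nu^{\vare,h}$ follows by polarization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:iso}]
Here $d^+=\kappa$ and $d^-=1/Y$, so the $++$ block of $G$ is that of $(\kappa+YT^2)^{-1}$. We replace $D$ by $\mathrm{Id}$ and $\sigma^2$ by $(Y/\kappa)\sigma^2$. In the new notation $\lambda_*=\lambda_\vare$, and
\[
J^\vare(\Sigma)=Q^*(\Sigma)+Y^{-1}\la f_\Sigma,Gf_\Sigma\ra,\qquad \kappa|r|^2\widehat{w^\vare}(r)=\la e_r^+,Gf_P\ra .
\]
Note that $\sigma\lambda_*^{-1/2}\lesssim t^{-1/4}$ and that $J^\eff(\Sigma)$ is comparable to $\lambda_*|\Sigma|^2$.

(a) Let $|\Sigma|=1$. By Proposition~\ref{p:flow}(a), replacing $\bar G_q^+$ by $\lambda(q)^{-1}$ in Proposition~\ref{p:sc}(b) causes an error $\prec\sigma\sum_qS_q\lambda(q)^{-3/2}\lesssim\sigma\lambda_*^{1/2}$. The claim follows from
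\[
\sum_qS_qc_q^2\lambda(q)^{-1}=\frac{\lambda_*-1}3\big(2|\Sigma|^2+(\tr\Sigma)^2\big)+O(\sigma^2).
\]

(b) We may assume $a\ge t^{-1/4}$. The deviation in (b) is smaller than $a$ if the conclusion of Proposition~\ref{p:dim} holds and $|J^\vare(\Sigma)/J^\eff(\Sigma)-1|\le ca$ for $\Sigma=\e_1\otimes\e_1$, $\e_2\otimes\e_2$ and their sum, with $c$ a small constant. Now use (a) and Markov's inequality.

(c) We have $0\le\lambda_*^2-\lambda(k)^2\le\sigma^2\log|k|$. Propositions~\ref{p:fluct} and \ref{p:flow}(a) therefore give
\[
\|W_k(\lambda_*Ge_k^+-e_k^+)\|\prec\sigma\lambda_*\lambda(k)^{-3/2}+\Big(\frac{\lambda_*}{\lambda(k)}-1\Big)\lesssim t^{-1/4}(1+\log|k|).
\]
Since $|r|^{-1}\le W_k(r)$, the left-hand side in (c) is $\prec t^{-1/4}\sum_k|k|^{-2}(1+\log|k|)|\widehat P(k)|$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Proofs of the analytical results}\label{s:proofs}
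\subsection{Reduction to the resolvent: Proofs of Proposition~\ref{p:dim} and Lemma~\ref{l:rep}}\label{s:dim}

\begin{proof}[Proof of Proposition~\ref{p:dim}]
We use the method of Prager and Synge \cite{PS}. Put $x_3=hz$, $O:=\{|z-\theta(x)|<\frac12\}$ and $\nabla_h:=(\nabla_x,h^{-1}\partial_z)$. Normalize $F$ so that $E^\vare(F)=1$, and let $(u,w)$ be a minimizer. With $\gamma(x,z):=F+\sym\nabla u-z\nabla^2w$ we have $\fint_O\Qp(\gamma)=1$.

\step1{Regularity}
In terms of $y:=(F+\sym\nabla u,\nabla^2w)$, the integrand of $\mathcal E^\vare$ is $\mathbb A(\theta)y\cdot y$, where $\mathbb A$ is a quadratic polynomial and $\mathbb A(\theta)\gtrsim\Theta^{-2}$. Bernstein's inequality gives $|\nabla^j\theta|\lesssim\Theta\vare^{-j}$, and hence $|\nabla^j\mathbb A(\theta)|\lesssim\Theta^2\vare^{-j}$. The Euler--Lagrange equation says that $\mathbb A(\theta)y$ is orthogonal to all fields $(\sym\nabla u',\nabla^2w')$, and difference quotients of $y$ are such fields. The usual difference quotient argument shows that $y$ is smooth and $\|\nabla^jy\|_{L^2}\lesssim\Theta^{1+4j}\vare^{-j}$ for $j\le2$. Thus $\gamma_j:=\sup_{|z|\le\Theta}|\nabla_x^j\gamma|$ satisfies
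\begin{equation}\label{eq:reg}
\|\gamma_j\|_{L^2(\T)}\lesssim\Theta^{2+4j}\vare^{-j}\quad(j=0,1,2),\qquad |\partial_z\gamma|\le\gamma_0 .
\end{equation}

\step2{Upper bound}
Let $\mathsf a$ be the linear map with $\Qp(F')=Q(F'+\mathsf a(F')\otimes\e_3)$ for all $F'$. Set $\zeta:=\int_\theta^z\mathsf a(\gamma)\,dz'$ and $v:=(u-z\nabla w,w/h)+h\zeta$. Then
\[
\sym(F+\nabla_hv)=\sym\big(\gamma+\mathsf a(\gamma)\otimes\e_3+h(\nabla_x\zeta,0)\big),\qquad|\nabla_x\zeta|\lesssim\gamma_1+|\nabla\theta|\gamma_0 .
\]
By \eqref{eq:reg}, $E^{\vare,h}(F)\le1+C\rho$.

\step3{Lower bound}
Let $\mathbb L$ be the symmetric tensor of $\Qp$. On $\T\times\R$ define $\tau:=\mathbf 1_O\mathbb L\gamma$ and
\[
\Psi(x,z):=\int_{-\infty}^z(z-z')\tau(x,z')\,dz',\qquad
\widehat\tau:=\begin{pmatrix}\partial_z^2\Psi&-h\diver\partial_z\Psi\\-h(\diver\partial_z\Psi)^T&h^2\diver\diver\Psi\end{pmatrix}.
\]
The field $\Psi$ is $C^1$ and piecewise smooth, and $\nabla_h\cdot\widehat\tau=0$ in distributions. Below the plate $\Psi=0$. Above it $\Psi=z\tau_0-\tau_1$, where $\tau_i:=\int z^i\tau\,dz$. The Euler--Lagrange equations read $\diver\tau_0=0$ and $\diver\diver\tau_1=0$, so $\widehat\tau$ vanishes outside $O$. Hence, for every $v\in H^1(O;\R^3)$,
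\[
\fint_O\widehat\tau:(F+\nabla_hv)=\fint_O\tau:F=\fint_O\tau:\gamma=1.
\]
In $O$ we have
\[
|\widehat\tau-\tau|\lesssim h(\gamma_1+|\nabla\theta|\gamma_0)+h^2\big(\gamma_2+|\nabla\theta|\gamma_1+(|\nabla\theta|^2+|\nabla^2\theta|)\gamma_0\big),
\]
so $\|\widehat\tau-\tau\|_{L^2}\lesssim\rho$. Since $\fint_OQ^*(\tau)=1$, the Cauchy--Schwarz inequality gives $1\le(1+C\rho)E^{\vare,h}(F)$.

\step4{The size of $\Theta$}
By Bernstein's inequality, $\|\theta\|_{L^\infty}$ is at most twice the maximum of $|\theta|$ over a grid of $O(\vare^{-2})$ points. Each $\theta(x)$ is Gaussian with variance $O(t)$. A union bound gives $\mathbb P(\Theta>Ct)\le\vare$ for large $C$. Outside this event $\rho\lesssim1/t$, and two-sided multiplicative bounds pass to the dual forms.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:rep}]
Since $T$ exchanges the signs $\pm$, the last claim is the Schur complement formula. For the others we maximize $2\Sigma:F+2\fint Pw-\mathcal E^\vare$ in Fourier variables. Let $v:=\sum_p|p|^2\widehat w(p)e_p^+$ and $\Xi:=-\theta\nabla^2w$, so that
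\[
\widehat\Xi(k)=\sum_p\widehat\theta(k-p)\,|p|^2\widehat w(p)\,n_p\otimes n_p .
\]
The bending energy is $\la v,Dv\ra$. Maximizing the zero mode over $F$ gives $Q^*(\Sigma)-2\Sigma:\widehat\Xi(0)=Q^*(\Sigma)-2\la f_\Sigma,v\ra$. For $k\ne0$, the matrices $\sym(a\otimes k)$ form the orthogonal complement of $n_k^\perp\otimes n_k^\perp$. Minimizing the energy of the mode $k$ over $\widehat u(k)$ therefore leaves
\[
\frac{|\widehat\Xi(k):n_k^\perp\otimes n_k^\perp|^2}{d^-(n_k)}=\frac{|\la e_k^-,Tv\ra|^2}{d^-(n_k)}.
\]
It remains to maximize $Q^*(\Sigma)+2\la f_P-f_\Sigma,v\ra-\la v,(D+TD^{-1}T)v\ra$. All operators preserve Fourier coefficients of real functions. Taking $P=0$ and $\Sigma=0$, respectively, proves the two formulas.
\end{proof}

\subsection{A priori estimate: Proof of Proposition~\ref{p:apriori}}
From the definitions,
\begin{equation}\label{eq:elem}
m(p,p+q)\le\min\{W_q(p),W_q(p+q)\}^2,\qquad \lambda(p)^2\le\lambda(r)^2\Big(1+C\log_+\frac{|r|}{|p|}\Big).
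\end{equation}
One power of the minimum absorbs the logarithm, so
\begin{equation}\label{eq:vertex}
\frac{m(p,p+q)}{\sqrt{\lambda(p)\lambda(p+q)}}\lesssim\frac{\min\{W_q(p),W_q(p+q)\}}{\lambda(q)}.
\end{equation}

\begin{lemma}[Lattice sums]\label{l:sums}
Let $\psi$ be a function on the unit circle with mean $\bar\psi$ and $\|\psi\|_{W^{1,\infty}}\lesssim1$. Let $p\in\Zs$.
\begin{enumerate}[label=(\alph*)]
\item $\sum_{q\in\mathcal A_j}S_q\psi(n_q)=\sigma^2\bar\psi+O(\sigma^2\rho_j)$ for $0\le j\le t$, where $\rho_j:=e^{-j}+e^{j-t}$.
\item Let $\mu_0\ge1$, $\beta\ge0$ and $\mu(q)^2:=\mu_0^2+\frac34\sigma^2s(q)$. Then
\[
\sum_{|q|>|p|}S_q\psi(n_q)\mu(q)^{-\beta}=\frac83\bar\psi\int_{\mu_0}^{\mu(p)}x^{1-\beta}\,dx+O(\sigma^2\mu_0^{-\beta}),
\]
and likewise for the sum over $|q|\ge|p|$.
\item $\sum_{|q|\le5|p|}S_q\,m(p,p+q)\lesssim\sigma^2$ and $\sum_r|S_{r-p}-\mathbf 1_{|r|>|p|}S_r|\,m(p,r)\lesssim\sigma^2$.
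\end{enumerate}
\end{lemma}
\begin{proof}
(a) This is a Riemann sum over an annulus with radii $e^{t-j-1}$ and $e^{t-j}$, on which $\chi=1+O(e^{-j})$.

(b) Sum (a) over the shells. The errors add up as claimed because $\sum_j\rho_j\lesssim1$ and $\mu^{-\beta}$ is monotone in $s$. Then substitute $\sigma^2ds=\frac83\mu\,d\mu$.

(c) The first bound follows from $S_qm(p,p+q)\lesssim\sigma^2|p|^{-2}$. Together with (a) it handles $|r|\le4|p|$ in the second sum. Let $|r|>4|p|$. If $r$ and $r-p$ both lie in $\mathcal Z$, then $|S_{r-p}-S_r|\lesssim\sigma^2|p||r|^{-3}$. If exactly one does, both have length comparable to $1/\vare$. Each case contributes $O(\sigma^2)$.
\end{proof}

We decompose $T=T_++T_-$ as in \eqref{eq:Tpm} and introduce weights that depend on the chaos level:
\[
K:=\ell^3,\qquad \Lambda_0:=\sqrt{K(\N+K^3)},\qquad \Lambda:=\sqrt{\Lambda_0^2+\lambda^2-1}.
\]
Then $\Lambda\ge\Lambda_0\ge K^2$ and $\Lambda\ge\lambda$. In the rest of this subsection, constants may depend on a bound for $|j|$.

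\begin{lemma}[Creation operator]\label{l:creation}
For $\beta\in[\frac12,\frac32]$, $j\in\R$ and $u\in\mathcal D$,
\[
\|\Lambda_0^j\Lambda^{-\beta/2}T_+u\|^2=\Big(\frac1{2-\beta}+O(K^{-1})\Big)\|\Lambda_0^j\Lambda^{1-\beta/2}u\|^2-\frac1{2-\beta}\|\Lambda_0^{j+1-\beta/2}u\|^2 .
\]
\end{lemma}
\begin{proof}
Since $T_+$ raises the level by one, we may assume $\N u=nu$. The weights at the levels $n$ and $n+1$ differ by a factor $1+O(K^{-3})$. It thus suffices to compute $\|\psi T_+u\|^2$, where $\psi(p)$ is the value of $\Lambda^{-\beta/2}$ at level $n$. By \eqref{eq:skor},
\[
\|\psi T_+u\|^2=\sum_qS_q\|\psi A_qu\|^2+\sum_{q,q'}\sqrt{S_qS_{q'}}\,(\psi A_qa_{q'}u,\psi A_{q'}a_qu).
\]

\step1{The diagonal term}
The mean of $\sin^4$ is $\frac38$. By Lemma~\ref{l:sums}(b),(c), the first sum is the quadratic form of the multiplier
\[
\sum_qS_qm(p,p+q)^2\psi(p+q)^2=\frac{\Lambda^{2-\beta}-\Lambda_0^{2-\beta}}{2-\beta}+O(\Lambda_0^{-\beta}).
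\]
The error is admissible, since $\Lambda_0^{-\beta}\le K^{-4}\Lambda^{2-\beta}$.

\step2{The exchange term}
Expand the inner product as a sum over the common wave vector $r$. Put $l:=r-q-q'$, $p:=l+q'$ and $p':=l+q$. Let $x_l(q)$ be the norm of the component of $\psi a_qu$ with wave vector $l+q$. Then $\sum_{l,q}x_l(q)^2=n\|\psi u\|^2$, and the second sum is bounded in modulus by
\[
\sum_l\sum_{q,q'\ne-l}\mathsf k_l(q,q')x_l(q)x_l(q'),\qquad
\mathsf k_l(q,q'):=\sqrt{S_qS_{q'}}\,\frac{\psi(r)m(p,r)}{\psi(p)}\,\frac{\psi(r)m(p',r)}{\psi(p')}.
\]
The second estimate in \eqref{eq:elem} also holds for $\Lambda$, so $\psi(r)/\psi(p)\lesssim(1+|q|/|p|)^{1/4}$. Hence $\psi(r)m(p,r)/\psi(p)\lesssim(|q|/|p|)^b$ for both $b=\frac14$ and $b=\frac34$, and likewise with primes. For $|q|\le|q'|$ we use
\[
\Big(\frac{|q|}{|p|}\Big)^{\frac34}\Big(\frac{|q'|}{|p'|}\Big)^{\frac14}
=\Big(\frac{|q|}{|q'|}\Big)^{\frac12}\Big(\frac{|q'|}{|l+q'|}\Big)^{\frac34}\Big(\frac{|q|}{|l+q|}\Big)^{\frac14}.
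\]
By symmetry we obtain, with $\xi(q):=|q|^{-1}\max\{1,|q|/|l+q|\}^{3/4}$,
\[
\mathsf k_l(q,q')\lesssim\xi(q)\xi(q')\min\Big\{\frac{|q|}{|q'|},\frac{|q'|}{|q|}\Big\}^{1/2}.
\]
Since $\sum_{0<|p|\le R}|p|^{-3/2}\lesssim R^{1/2}$, the sum of $\xi^2$ over any dyadic annulus is $O(1)$, uniformly in $l$. Thus $\sum_{q'}\mathsf k_l(q,q')\xi(q')\lesssim\xi(q)$. By Schur's test, the exchange term is $O(n\|\psi u\|^2)$. This is admissible, since $n\le\Lambda^2/K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:apriori}]
Let $f:=(D+iT)u$ and
\[
X:=\|\Lambda_0^j\Lambda^{1/2}u\|,\qquad Z:=\|\Lambda_0^{j+1/2}u\|,\qquad \Gamma:=\|\Lambda_0^{j+1}\Lambda^{-1/2}f\|.
\]

\step1{Creation dominates annihilation}
Put $\delta:=1/\ell$ and $\varphi:=\Lambda_0^{j+\delta/2}$. Note that $K^{-1}=\delta^3$. For small $\vare$, Lemma~\ref{l:creation} with $\beta=1+\delta$ gives
\[
\|\varphi\Lambda^{-\frac{1+\delta}2}T_+u\|\ge(1+\tfrac\delta4)\|\varphi\Lambda^{\frac{1-\delta}2}u\|-2Z.
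\]
With $\beta=1-\delta$ it gives $\|\varphi^{-1}\Lambda^{-\frac{1-\delta}2}T_+y\|\le\|\varphi^{-1}\Lambda^{\frac{1+\delta}2}y\|$ for all $y\in\mathcal D$. By duality,
\[
\|\varphi\Lambda^{-\frac{1+\delta}2}T_-u\|\le\|\varphi\Lambda^{\frac{1-\delta}2}u\|.
\]
The triangle inequality yields $\frac\delta4\|\varphi\Lambda^{\frac{1-\delta}2}u\|\le\|\varphi\Lambda^{-\frac{1+\delta}2}Tu\|+2Z$. Now $1\le(\Lambda/\Lambda_0)^\delta\le(Ct)^\delta\lesssim1$ and $iTu=f-Du$. Therefore
\begin{equation}\label{eq:X}
X\lesssim\ell(\Gamma+Z).
\end{equation}

\step2{Weighted energy estimate}
Test the equation with $\Phi u$, where $\Phi=\Phi(\N):=\Lambda_0^{2j+1}$, and take the real part. As $T$ is symmetric,
\[
Z^2\lesssim X\Gamma+|(u,[\Phi,T_+]u)|.
\]
We have $[\Phi,T_+]=(\Phi(\N)-\Phi(\N-1))T_+$, and
\[
0\le\Phi(\N)-\Phi(\N-1)\lesssim\frac{\Phi}{\N+K^3}=K\Lambda_0^{2j-1}\le K^{-1}\Lambda_0^{2j}.
\]
Lemma~\ref{l:creation} with $\beta=1$ gives $Z^2\lesssim X\Gamma+K^{-1}X^2$. Inserting this in \eqref{eq:X}, we find $X^2\lesssim\ell^2(\Gamma^2+X\Gamma)+\ell^{-1}X^2$. Hence $X\lesssim\ell^2\Gamma$ for small $\vare$. Use this with $2j$ in place of $j$, together with $\Lambda\ge\lambda$ and $\N+1\le\Lambda_0^2\le K^4(\N+1)$. This proves the estimate, and $u=Ge_k^\pm$ gives \eqref{eq:Gk}.
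\end{proof}

\subsection{Long-wave fluctuations: Proof of Proposition~\ref{p:fluct}}
\begin{proof}
Since $G^*(g)=G(-g)$, it suffices to treat $G$. We write the proof for $v:=Ge_k^+$; the other sign is identical.

\step1{Regular configurations}
For a finite multiset $\mathbf q$ in $\mathcal Z$ let $p(\mathbf q):=k+\sum_{q\in\mathbf q}q$. If $p(\mathbf q)\ne0$, let $e_{\mathbf q}:=H_{\mathbf q}e^\pm_{p(\mathbf q)}$ with the sign $(-1)^{|\mathbf q|}$, where $H_{\mathbf q}$ is the Hermite basis of Appendix~\ref{s:chaos}. The operator $T_+$ maps $e_{\mathbf q}$ to a combination of the $e_{\mathbf q\cup q}$, and $T_-$ maps it to a combination of the $e_{\mathbf q\setminus q}$. So the closed span of these vectors reduces $D+iT$, and it contains $v$. In particular $\E v=\bar G_k^+e_k^+$, that is, $\E R_k^+=0$.

Fix $\eta>0$ and set
\[
N:=\lceil t^\eta\rceil,\qquad M:=2^N,\qquad r_i:=M^{N+1-i}|k|\quad(1\le i\le N).
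\]
Call $\mathbf q$ \emph{regular} if $|\mathbf q|\le N$ and $|p(\mathbf q')|>r_{|\mathbf q'|}$ for every nonempty submultiset $\mathbf q'$ of $\mathbf q$. Let $\Pi$ be the orthogonal projection onto the span of the $e_{\mathbf q}$ with $\mathbf q$ regular. The empty multiset is regular, and submultisets of regular ones are regular. Hence $\Pi e_k^+=e_k^+$ and $(1-\Pi)T_-\Pi=0$. For $u:=(1-\Pi)v$ we obtain
\begin{equation}\label{eq:exit}
(D+iT)u=i[\Pi,T]v=i(L^*-L)v,\qquad L:=(1-\Pi)T_+\Pi .
\end{equation}
We split $L=L_1+L_2$, with $L_1:=L\mathbf 1_{\N<N}$ and $L_2:=L\mathbf 1_{\N=N}$.

\step2{Estimate of $L_1$}
The multiplicities in a multiset of at most $N$ elements sum to at most $N$. By \eqref{eq:herm} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:L1}
\|\lambda^{-1/2}L_1\lambda^{-1/2}\|^2\le N\sup_{\mathbf q}\ \sum_{q:\ \mathbf q\cup q\text{ not regular}}\frac{S_q\,m(p,p+q)^2}{\lambda(p)\lambda(p+q)}.
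\end{equation}
The supremum is over regular $\mathbf q$ with $|\mathbf q|<N$, and $p=p(\mathbf q)$. For each $q$ in the sum there is a submultiset $\mathbf q'$ of $\mathbf q$ with $|p(\mathbf q')+q|\le r_{|\mathbf q'|+1}$.

If $\mathbf q'$ is empty, then $|q|\le2r_1$. We have $|p|\ge|k|$ and $\log(2r_1/|k|)\lesssim N^2$. By \eqref{eq:vertex} and \eqref{eq:elem}, these $q$ contribute at most a constant times
\[
\sum_{|q|\le2r_1}S_q\lambda(q)^{-2}\min\{1,|q|/|k|\}^2\lesssim\sigma^2N^4\lambda(k)^{-2}.
\]
If $|\mathbf q'|=i\ge1$, then $|p(\mathbf q')|>Mr_{i+1}$. So $q$ is one of $O(r_{i+1}^2)$ lattice points, each of length at least $Mr_{i+1}/2$, and these contribute $O(\sigma^2M^{-2})$. There are at most $2^N$ choices of $\mathbf q'$, and $2^NM^{-2}\le\lambda_*^{-2}$ for small $\vare$. Altogether,
\[
\|\lambda^{-1/2}L_1\lambda^{-1/2}\|\lesssim\sigma N^{5/2}\lambda(k)^{-1},
\]
and the same bound holds for $L_1^*$.

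\step3{Conclusion}
As in \eqref{eq:L1}, $\|L_2\|^2\le(N+1)\sum_qS_q\lesssim N\sigma^2t$. Both $L_2$ and $L_2^*$ vanish on the levels below $N$. By \eqref{eq:Gk} with $j\ge3/\eta$, we have $\|\mathbf 1_{\N\ge N}v\|\le t^{-2}$ for small $\vare$. The right-hand side of \eqref{eq:exit} lies in the levels up to $N+1$. Proposition~\ref{p:apriori} thus yields
\[
\|\lambda^{1/2}u\|\le\ell^CN\big(\sigma N^{5/2}\lambda(k)^{-1}\|\lambda^{1/2}v\|+\sigma N^{1/2}t^{-3/2}\big)\le t^{4\eta}\sigma\lambda(k)^{-3/2}.
\]
Finally, $R_k^+=u+\Pi R_k^+$. The vector $\Pi R_k^+$ has mean zero, so it involves only wave vectors $|p|>M|k|$, on which $W_k\le M^{-1}$. Moreover,
\[
\|R_k^+\|\le\|v-D^{-1}e_k^+\|=\|GTD^{-1}e_k^+\|\lesssim\sigma\sqrt t .
\]
Hence $\|W_k\lambda^{1/2}\Pi R_k^+\|\lesssim\sigma t2^{-N}$, which is smaller than $\sigma\lambda_*^{-3/2}$ for small $\vare$. Since $\eta$ was arbitrary, the claim follows.
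\end{proof}

\subsection{Self-consistent equations: Proof of Proposition~\ref{p:sc}}
\begin{proof}
By \eqref{eq:vertex} and Lemma~\ref{l:sums}(b), for all $y,z\in L^2(\Omega;\mathsf H)$,
\begin{equation}\label{eq:bil}
\E|\la y,A_qz\ra|\lesssim\lambda(q)^{-1}\|W_q\lambda^{1/2}y\|\,\|\lambda^{1/2}z\|,\qquad \sum_qS_q\lambda(q)^{-5/2}\lesssim1 .
\end{equation}

\step1{Proof of (a)}
Let $v:=Ge_k^\pm$. We test $(D+iT)v=e_k^\pm$ with $e_k^\pm$ and take the expectation. The term $T_+v$ has mean zero, and $a_qv=-i\sqrt{S_q}GA_qv$ by \eqref{eq:dG}. With $r:=k+q$ we get
\[
1=d^\pm(n_k)\bar G_k^\pm+\sum_{q\ne-k}S_q\,m(k,r)\,(G^*e_r^\mp,A_qv).
\]
Since $R$ and $\widetilde R$ have mean zero,
\[
(G^*e_r^\mp,A_qv)=m(k,r)\bar G_r^\mp\bar G_k^\pm+(\widetilde R_r^\mp,A_qR_k^\pm).
\]
By \eqref{eq:Gk}, $\|\lambda^{1/2}R_k^\pm\|\le\|\lambda^{1/2}v\|\prec\lambda(k)^{-1/2}$. If $|q|>2|k|$, then $|r|$ and $|q|$ are comparable, and \eqref{eq:bil} and Proposition~\ref{p:fluct} give
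\[
|(\widetilde R_r^\mp,A_qR_k^\pm)|\prec\sigma\lambda(q)^{-5/2}\lambda(k)^{-1/2}.
\]
If $|q|\le2|k|$, we bound this term by $C\|R_k^\pm\|$ and use the first part of Lemma~\ref{l:sums}(c). Summing over $q$,
\[
\Big|\bar G_k^\pm\Big(d^\pm(n_k)+\sum_rS_{r-k}\,m(k,r)^2\bar G_r^\mp\Big)-1\Big|\prec\sigma\lambda(k)^{-1/2}.
\]
By Lemma~\ref{l:sums}(a),(c) and $\bar G_r^\mp\lesssim1$, the bracket equals $B_j^\pm(n_k)+O(\sigma^2)$. Since $\bar G_k^\pm\prec\lambda(k)^{-1}$, (a) follows.

\step2{Proof of (b)}
Let $v:=Gf_\Sigma$ and $v_q:=\la e_q^+,v\ra$. We have $\|\lambda^{-1/2}f_\Sigma\|^2\lesssim\lambda_*$, so Proposition~\ref{p:apriori} gives $\|(\N+1)\lambda^{1/2}v\|\prec\lambda_*^{1/2}$. We insert $\overline{g_q}=a_{-q}^*+a_q$ and $a_qv=\sqrt{S_q}G(c_qe_q^+-iA_qv)$ into $\la f_\Sigma,v\ra$. Using $A_q^*e_q^+=0$, we obtain the pointwise identity
\[
\la f_\Sigma,v\ra-\sum_qS_qc_q^2\bar G_q^+
=\sum_q\sqrt{S_q}\,c_qa_{-q}^*v_q+\sum_qS_qc_q^2\la e_q^+,R_q^+\ra-i\sum_qS_qc_q\la\widetilde R_q^+,A_qv\ra .
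\]
By \eqref{eq:skor} and $S_q\lesssim\sigma^2$, the first sum has $L^2(\Omega)$-norm $\lesssim\sigma\|(\N+1)^{1/2}v\|\prec\sigma\lambda_*^{1/2}$. By Proposition~\ref{p:fluct}, the second has $L^2(\Omega)$-norm $\prec\sigma\sum_qS_q\lambda(q)^{-2}\prec\sigma$. By \eqref{eq:bil} and Proposition~\ref{p:fluct}, the third has $L^1(\Omega)$-norm $\prec\sigma\lambda_*^{1/2}$.
\end{proof}

\subsection{Averaged resolvent: Proof of Proposition~\ref{p:flow}}
\begin{proof}[Proof of (a)]
Put $\lambda_j:=(1+\frac34\sigma^2j)^{1/2}$. We will use $\sum_{i<j}\sigma^2\lambda_i^{-\beta}\lesssim\lambda_j^{2-\beta}$ for $\beta\in\{\frac12,\frac32\}$.

\step1{A recursion for two numbers}
For $D=\mathrm{Id}$ we have $\bar G^+=\bar G^-=:\bar G$, and $\bar G$ is invariant under the rotations and reflections of $\mathbb Z^2$. Let $\phi,\phi_r$ be the angles of $n,n_r$. From $\sin^4\phi=\frac38-\frac12\cos2\phi+\frac18\cos4\phi$ we get $B_j^\pm=U_j+V_j\cos4\phi$, where
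\[
U_j:=1+\frac38\sum_{s(r)<j}S_r\bar G_r,\qquad V_j:=\frac18\sum_{s(r)<j}S_r\bar G_r\cos4\phi_r .
\]
Since $\bar G>0$, we have $U_j\ge1$ and $|V_j|\le U_j/3$. Thus $\|1/B_j^\pm\|_{W^{1,\infty}}\lesssim1/U_j$. Fix $\eta>0$ and put $\delta_j:=\sigma t^\eta\lambda_j^{-1/2}+\rho_j$. Proposition~\ref{p:sc}(a) and Lemma~\ref{l:sums}(a) yield
\begin{align}
U_{j+1}-U_j&=\tfrac38\sigma^2\big((U_j^2-V_j^2)^{-1/2}+O(\delta_j/U_j)\big),\nonumber\\
V_{j+1}-V_j&=\tfrac18\sigma^2\Big(-V_j\fint\frac{\cos^2\phi\,d\phi}{U_j^2-V_j^2\cos^2\phi}+O(\delta_j/U_j)\Big).\label{eq:V}
\end{align}
In \eqref{eq:V} we symmetrized $\fint\cos\phi/(U_j+V_j\cos\phi)$ under $\phi\mapsto\phi+\pi$. By \eqref{eq:Gk}, $(U_{j+1}-U_j)^2\lesssim\sigma^2\delta_j$. Hence
\begin{equation}\label{eq:U}
U_{j+1}^2-U_j^2=\tfrac34\sigma^2\big((1-V_j^2/U_j^2)^{-1/2}+O(\delta_j)\big).
\end{equation}

\step2{Solving the recursion}
Summing \eqref{eq:U} gives $U_j^2\ge\lambda_j^2-C\sigma t^\eta\lambda_j^{3/2}$. So either $U_j\ge\lambda_j/2$, or $\lambda_j\lesssim t^{2\eta}\le t^{2\eta}U_j$. As $\eta$ is arbitrary, $1/U_j\prec1/\lambda_j$.

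The main term in \eqref{eq:V} is $O(\sigma^2)$, and its sign is opposite to that of $V_j$. Therefore
\[
|V_{j+1}|\le\max\{|V_j|,C\sigma^2\}+C\sigma^2\delta_j/U_j,
\]
which gives $|V_j|\prec\sigma\lambda_j^{1/2}$. Hence $V_j^2/U_j^2\le|V_j|/U_j\prec\sigma\lambda_j^{-1/2}$. Summing \eqref{eq:U} again, we find $|U_j^2-\lambda_j^2|\prec\sigma\lambda_j^{3/2}$. For $j=\lfloor s(k)\rfloor$ we have $\lambda(k)=\lambda_j+O(\sigma^2)$, and so $|B_j^\pm-\lambda(k)|\prec\sigma\lambda(k)^{1/2}$. Proposition~\ref{p:sc}(a) and \eqref{eq:Gk} now give $|\bar G_k\lambda(k)-1|\prec\sigma\lambda(k)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of (b)]
Here constants may depend on $\sigma$. For a positive continuous function $\varphi$ on the unit circle let
\[
[\varphi]:=\osc\log\varphi,\qquad \mathcal K\varphi(n):=\fint(n\cdot n'^\perp)^4\varphi(n')\,dn'.
\]
Then $[1/\varphi]=[\varphi]$ and $[\varphi_1+\varphi_2]\le\max\{[\varphi_1],[\varphi_2]\}$.

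\step1{A contraction property}
We claim that $[\mathcal K\varphi]\le\vartheta[\varphi]$ for a universal $\vartheta<1$. This is a statement of Birkhoff type \cite{Bir}, but our kernel has zeros, so we argue directly. Normalize $\varphi$ so that $1\le\varphi\le R:=e^{[\varphi]}$.

Splitting the circle according to whether $|n\cdot n'^\perp|\le R^{-1/5}$, and using $\mathcal K\varphi\ge\frac38$, we find for every $n$ that
\[
\max\mathcal K\varphi\le\fint\varphi\le CR^{4/5}+R^{4/5}\mathcal K\varphi(n)\le C'R^{4/5}\mathcal K\varphi(n).
\]
This proves the claim for $R\ge R_0$, with $R_0$ universal. Next, the kernels belonging to two directions $n_1,n_2$ have the same mass, and their pointwise minimum carries at least a universal fraction $c\in(0,1)$ of it. Thus $\frac83\mathcal K\varphi(n_i)=cy+(1-c)y_i$ with $y,y_1,y_2\in[1,R]$, and $[\mathcal K\varphi]\le\log(c+(1-c)R)$. The right-hand side is a convex function of $\log R$ that vanishes at $R=1$ and is less than $\log R_0$ at $R=R_0$. This proves the claim for $R\le R_0$.

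\step2{Two-sided bounds}
Let $I$ be the set of integers in $[\sqrt t,t-\sqrt t]$, and let $j\in I$. By \eqref{eq:Gk}, $B_j^\pm\le\ell^C\sqrt j$. As $B_j^\pm$ is a trigonometric polynomial of degree at most four, its derivative obeys a bound of the same form. For $k\in\mathcal A_j$, Proposition~\ref{p:sc}(a) reads
\begin{equation}\label{eq:GB}
\bar G_k^\pm B_j^\pm(n_k)=1+O(t^{-1/9}).
\end{equation}
With \eqref{eq:Gk} this gives $B_j^\pm(n_k)\ge\ell^{-C}\sqrt j$. These directions $n_k$ are $O(e^{-\sqrt t})$-dense in the circle. Hence
\begin{equation}\label{eq:Bbound}
\ell^{-C}\sqrt j\le B_j^\pm\le\ell^C\sqrt j\qquad\text{on the whole circle.}
\end{equation}
Since $\rho_j\le2e^{-\sqrt t}$, it follows from \eqref{eq:GB} and Lemma~\ref{l:sums}(a) that, pointwise on the circle,
\begin{equation}\label{eq:Bflow}
B_{j+1}^\pm-B_j^\pm=\sigma^2\big(1+O(t^{-1/9})\big)\,\mathcal K(1/B_j^\mp).
\end{equation}

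\step3{Iteration}
Let $N:=\lfloor\sqrt\ell\rfloor$. For $0\le i\le N$ set
\[
j_i:=\lceil t^{\frac12+\frac i{4N}}\rceil,\qquad x_i:=\max\big\{[B_j^+],[B_j^-]:\ j\in I,\ j\ge j_i\big\}.
\]
By \eqref{eq:Bbound}, $x_0\lesssim\log\ell$. Also $B_{j_i}^\pm\le\ell^Ce^{-\sqrt\ell/8}B_j^\pm$ for $j\in I$ with $j\ge j_{i+1}$. So, up to a factor $1+o(1)$, $B_j^\pm$ is the sum of the increments \eqref{eq:Bflow} from $j_i$ to $j-1$. Step~1 gives $x_{i+1}\le\vartheta x_i+o(1)$, uniformly in $i$. Thus $x_N\le C\vartheta^N\log\ell+o(1)\to0$. In view of \eqref{eq:GB} and \eqref{eq:Bbound}, the claim holds with $b_j:=1/B_j^+(\e_1)$.
\end{proof}

\appendix
\section{Appendix: Wiener chaos}\label{s:chaos}
The following facts are standard; see \cite{Jan}. We take for $\Omega$ the finite-dimensional space of values of $(g_q)_{q\in\mathcal Z}$. Let $a_q:=\partial/\partial g_q$ be the Wirtinger derivative, so that $a_qg_{q'}=\delta_{qq'}$. Gaussian integration by parts shows that its adjoint in $L^2(\Omega)$ satisfies
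\[
g_q=a_q^*+a_{-q},\qquad[a_q,a_{q'}^*]=\delta_{qq'}.
\]
For a finite multiset $\mathbf q$ in $\mathcal Z$, let $|\mathbf q|$ be its cardinality, $\#_q(\mathbf q)$ the multiplicity of $q$, and $H_{\mathbf q}$ the normalization of $(\prod_{q\in\mathbf q}a_q^*)1$. These Hermite polynomials form an orthonormal basis of $L^2(\Omega)$, and
\begin{equation}\label{eq:herm}
a_q^*H_{\mathbf q}=\sqrt{\#_q(\mathbf q)+1}\,H_{\mathbf q\cup q},
\end{equation}
where $\mathbf q\cup q$ is $\mathbf q$ with one more copy of $q$. The number operator $\N:=\sum_qa_q^*a_q$ satisfies $\N H_{\mathbf q}=|\mathbf q|H_{\mathbf q}$. We call its eigenspaces \emph{levels}.

These operators also act on $L^2(\Omega;\mathsf H)$, and they preserve $\mathcal D:=\bigcap_j\operatorname{Dom}(\N^j)$. For $u_q\in\mathcal D$, the commutation relation and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:skor}
\Big\|\sum_qa_q^*u_q\Big\|^2=\sum_q\|u_q\|^2+\sum_{q,q'}(a_{q'}u_q,a_qu_{q'})\le\sum_q\|(\N+1)^{1/2}u_q\|^2 .
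\end{equation}
The same holds for scalar $u_q$. On $\mathcal D$ we have $T=T_++T_-$, with the mutually adjoint operators
\begin{equation}\label{eq:Tpm}
T_+:=\sum_q\sqrt{S_q}\,a_q^*A_q,\qquad T_-:=\sum_q\sqrt{S_q}\,a_qA_q^* .
\end{equation}
Finally, the resolvent identity gives
\begin{equation}\label{eq:dG}
\frac{\partial G}{\partial g_q}=-i\sqrt{S_q}\,GA_qG,
\end{equation}
so all derivatives of $G$ are bounded on $\Omega$. Since $\N$ is a differential operator with polynomial coefficients, $Gf\in\mathcal D$ for every $\mathsf H$-valued polynomial $f$.

\end{document}
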